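# Uniqueness Implies Optimal Mixing for the Potts Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Swendsen-Wang and Glauber dynamics are the standard Markov chains for sampling from the ferromagnetic Potts model. Most proofs of optimal mixing require correlations to decay in the presence of arbitrary pinned spins, and this property can fail inside the uniqueness region. We show that it is not needed. On any sequence of bounded-degree graphs, at any temperature above the uniqueness threshold of the sequence, the Swendsen-Wang dynamics mixes in $O(\log n)$ steps and the Glauber dynamics in $O(n\log n)$ steps. As a consequence, we obtain these bounds on $\mathbb Z^d$ throughout the high-temperature phase, on random regular graphs throughout the tree uniqueness region, and, when $q$ exceeds an absolute constant, on every graph of maximum degree $\Delta$ up to the exact tree threshold. The proof reveals the configuration one cluster at a time and uses local updates to control the entropy carried by large clusters.

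## 1 Introduction

A spin system is in its uniqueness region when a distant boundary condition has vanishing influence on any given spin. Local Markov chains are expected to converge quickly in this region, and on many graphs they are known to be slow just outside it. This paper proves the expected upper bound for the ferromagnetic Potts model, with no assumption on the geometry of the graph other than bounded degree.

Let $G=(V,E)$ be a graph on $n$ vertices, let $q\ge2$ be an integer and let $\beta>0$. The *Potts model* is the distribution on $[q]^V$ given by
$$\mu(\sigma)\propto e^{\beta|M(\sigma)|},$$
where $M(\sigma)$ is the set of monochromatic edges. The case $q=2$ is the Ising model.

The *Glauber dynamics* resamples the spin of a uniformly random vertex given all the others. A step of the *Swendsen-Wang (SW) dynamics* has two parts:

1. Open each edge of $M(\sigma)$ independently with probability $p=1-e^{-\beta}$.
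2. Give each cluster of open edges a new, independent, uniform spin.

At stationarity the open edges follow the *random-cluster model*, which has its own single-edge heat-bath dynamics. The *mixing time* of a chain is the number of steps needed to come within total variation distance $1/4$ of stationarity from the worst start. The *relaxation time* is the inverse spectral gap.

Optimal mixing is known under strong spatial mixing on $\mathbb Z^d$ [MO, BCPSV] and under spectral independence on general graphs [CLV, BCCPSV]. Both hypotheses concern all pinnings. On regular trees, Blanca, Chen, Štefankovič and Vigoda [BCSV] proved $O(\log n)$ mixing of the SW dynamics throughout the uniqueness region by using the recursive structure of the tree. For the Ising model, Mossel and Sly [MS] reached the tree uniqueness threshold on all graphs. For $q\ge3$, the published results on general graphs stop short of that threshold [BGP, BCCPSV]. There is a real obstruction: spectral independence can fail below the threshold, even on trees [BGPZ, Remark 1.4].

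Our hypothesis involves no pinnings. Let $S_r(v)$ be the set of vertices at distance $r$ from $v$, and set
$$\theta_{G,\beta}(r)=\max_{v\in V}\ \frac q{q-1}\Big(\mu\big(\sigma_v=1\mid\sigma\equiv1\text{ on }S_r(v)\big)-\frac1q\Big).$$
For a sequence of graphs $\mathcal G=(G_n)$, where $G_n$ has $n$ vertices, the *uniqueness threshold* is
$$\beta_u(\mathcal G)=\sup\Big\{\beta:\ \lim_{r\to\infty}\limsup_{n\to\infty}\theta_{G_n,\beta}(r)=0\Big\}.$$
No rate of decay is assumed.

**Theorem 1.** *Let $q\ge2$, let $\mathcal G$ be a sequence of graphs of maximum degree at most $\Delta$, and let $\beta<\beta_u(\mathcal G)$. On $G_n$:*

1. *the SW dynamics has mixing time $O(\log n)$ and relaxation time $O(1)$;*
2. *the Glauber dynamics has mixing time $O(n\log n)$;*
3. *the heat-bath dynamics for the random-cluster model has mixing time $O(n\log n)$.*

The bound in part 2 is optimal by the lower bound of Hayes and Sinclair [HSi].

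For an infinite transitive graph $\Gamma$ of finite degree, let $\beta_c(\Gamma)$ be the supremum of those $\beta$ for which $\theta_{\Gamma,\beta}(r)\to0$. This is the usual critical point. For the $\Delta$-regular tree it equals [Hä]
$$\beta_u(q,\Delta)=\log\Big(1+\inf_{x>1}\frac{(x-1)(x^{\Delta-1}+q-1)}{x^{\Delta-1}-x}\Big).\tag{1}$$

**Theorem 2.** *For every $q\ge2$, the conclusions of Theorem 1 hold in the following cases:*

1. *on all finite subgraphs of a transitive graph $\Gamma$ when $\beta<\beta_c(\Gamma)$, and on $d$-dimensional tori when $\beta<\beta_c(\mathbb Z^d)$;*
2. *with high probability on a random $\Delta$-regular graph, when $\beta<\beta_u(q,\Delta)$.*

The closest earlier work is by Blanca, Gheissari, Park and Zhang [BGPZ]. On random regular graphs they proved $n\,\mathrm{polylog}\,n$ mixing for the Glauber dynamics and $O(\log n)$ mixing for the SW dynamics. On cubes and tori they proved $n^{2+o(1)}$ mixing for the Glauber dynamics, and left $O(n\log n)$ open. Their arguments use local tree structure in the first case and subexponential growth in the second. Fast mixing of the random-cluster dynamics on these two families was obtained earlier in [BG, HSp].

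Our last result concerns worst-case graphs.

**Theorem 3.** *There is an absolute constant $q_0$ such that, for all $q\ge q_0$, $\Delta\ge3$ and $\beta<\beta_u(q,\Delta)$, the conclusions of Theorem 1 hold on every graph of maximum degree at most $\Delta$.*

The threshold is sharp: just above it, both the Glauber and the SW dynamics are exponentially slow on random regular graphs [CGGRSV]. We do not prove Theorem 3 for $3\le q<q_0$. For those $q$, Theorem 1 reduces it to a static statement, namely that $\beta_u(\mathcal G)\ge\beta_u(q,\Delta)$ for every $\mathcal G$.

**Our techniques.** We prove a log-Sobolev inequality with a localization scheme in the sense of Chen and Eldan [CE]. The scheme reveals whole clusters instead of spins. What remains is then always a Potts model with *free* boundary, so unfavorable pinnings never appear. The price is that a cluster of size $k$ is revealed at rate $k$, and its entropy can be lost very quickly.

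We charge this loss to the Dirichlet form by resampling small balls, called *holes*, centered in the cluster. By uniqueness, reversing such an update is unlikely to reconnect the center, so each hole gains a small constant factor. This gain must beat the number of places where the hole could have been, and on nonamenable graphs that number grows exponentially with the radius. We handle this with two radii and a uniform integrability estimate. Clusters surrounded by other large clusters need a second construction.

The principle that bad configurations are harmless because the dynamics leaves them quickly is the "shattering-escape dichotomy" of [BGPZ]. Our implementation is different and does not use their results.

**Paper organization.** Section 2 collects standard facts. Section 3 derives Theorem 1 from an inequality for single clusters, Theorem 6. Section 4 contains the equilibrium estimates, and Section 5 proves Theorem 6. Theorems 2 and 3 are proved in Section 6.

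## 2 Preliminaries

**Notation.** We assume $\Delta\ge3$. Distances are measured in $G=G_n$. We write $B_r(x)$ for a ball and $Y^{+r}$ for the $r$-neighborhood of a set $Y$, so that $|Y^{+r}|\le\Delta^{r+1}|Y|$. We abbreviate $\theta_{G,\beta}$ to $\theta$. The notation $\lesssim$ hides constants depending only on $q,\Delta,\beta$ and $\mathcal G$. In Sections 3–5 we fix $\beta<\beta_u(\mathcal G)$ and take $n$ large. The finitely many remaining graphs affect only the constants.

**The joint model.** For $U\subseteq V$, the Edwards-Sokal measure on $G[U]$ gives a pair $\xi=(\sigma,\omega)$ the probability
$$\mathbb P_U(\sigma,\omega)\propto(e^\beta-1)^{|\omega|}\,\mathbf 1\{\omega\subseteq M(\sigma)\}.$$
Its spin marginal is the Potts model. Its edge marginal is the random-cluster measure $\phi_U$, with partition function $Z(U)=\sum_\omega(e^\beta-1)^{|\omega|}q^{\#\text{clusters}}$.

In the *wired* measure $\phi^A_U$, all clusters meeting $A$ are counted as one. We write $C_v$ for the cluster of $v$ and $\mathcal C_A$ for the union of the clusters meeting $A$. An event or function is *supported on* $A$ if it is determined by the spins and edges of $G[A]$.

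We use the following facts; see [G].

- **(P1)** Given a collection of clusters that occupies a set $W$, the rest of the configuration has law $\mathbb P_{U\setminus W}$.
- **(P2)** The measures $\phi_U^A$ are monotonic and satisfy the FKG inequality. They increase stochastically with $\beta$, with $A$, and when edges are added. Conditional edge probabilities are bounded away from $0$ and $1$, and wiring $k$ more vertices multiplies probabilities by at most $q^k$. Given the spins on $A$, the edges not inside $A$ have law $\phi_U^A$ conditioned on a decreasing event.
- **(P3)** We have $\theta(r)=\max_v\phi_{B_r(v)}^{S_r(v)}(v\leftrightarrow S_r(v))$. Hence $v$ is joined to $S_r(v)$ with probability at most $\theta(r)$ in any subgraph of $G$, if all wired vertices are at distance at least $r$ from $v$.

**Lemma 4.** *Let $O$ be an event of positive probability supported on $A\subseteq U$. The measures $\mathbb P_U(\cdot\mid O)$ and $\mathbb P_U$ can be coupled, together with a set $\mathcal C$ distributed as $\mathcal C_A$ under $\phi_U^A$, so that the two configurations agree outside $\mathcal C$ and all edges leaving $\mathcal C$ are closed in both.*

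*Proof.* Sample both configurations on $G[A]$. Then explore $\mathcal C_A$ under $\phi_U^A$ edge by edge, sampling each explored edge in all three configurations with a common uniform variable. By (P2), an edge that is closed in the wired configuration is closed in the other two. When the exploration ends, both configurations have law $\mathbb P_{U\setminus\mathcal C}$ outside $\mathcal C$, and we take them equal there. ∎

**Analytic tools.** For $f\ge0$ let $\operatorname{Ent}f=\mathbb E[f\log f]-\mathbb Ef\log\mathbb Ef$. We use the inequalities
$$\operatorname{Var}\sqrt f\le\mathbb E\big(\sqrt f-\sqrt{\mathbb Ef}\big)^2\le\operatorname{Ent}f,$$
and, when $\mathbb Ef=1$,
$$\mathbb E[fF]\le\operatorname{Ent}f+\log\mathbb Ee^F\quad\text{for every function }F.\tag{2}$$
Given $U$ and $f$ with $\mathbb E_Uf=1$, we write $\nu=f\,\mathbb P_U$, and for an event $O$ we set
$$H(O)=\big(\sqrt{\nu(O)}-\sqrt{\mathbb P_U(O)}\big)^2 .$$
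We write $\operatorname{Var}_x$ for the variance over $\sigma_x$ given the other spins.

## 3 Uniqueness implies fast mixing: Proof of Theorem 1

All three bounds come from one log-Sobolev inequality.

**Theorem 5.** *Every $f:[q]^V\to\mathbb R_{\ge0}$ satisfies $\operatorname{Ent}_\mu f\lesssim\sum_x\mathbb E_\mu\operatorname{Var}_x\sqrt f$.*

We deduce Theorem 5 from an inequality for single clusters. Let $a$ range over the connected subsets of $U$, each equipped with a spin, and let $E_a$ be the event that $a$ is a cluster with that spin. For a radius $r\ge0$ and a function $f$ of the spins, set
$$\operatorname{osc}_x(\sigma)=\max\big\{|\sqrt{f(\sigma)}-\sqrt{f(\sigma')}|:\ \sigma'=\sigma\text{ outside }B_r(x)\big\}.$$

**Theorem 6.** *There is a constant $r$ such that, for every $U\subseteq V$ and every $f:[q]^U\to\mathbb R_{\ge0}$ with $\mathbb E_Uf=1$,*
$$\sum_a|a|^2H(E_a)\ \lesssim\ \operatorname{Ent}_Uf+\mathcal J,\qquad\text{where }\ \mathcal J=\sum_{x\in U}\mathbb E_U\big[\,|C_x|\operatorname{osc}_x^2\big].$$

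### 3.1 Revealing clusters: Proof of Theorem 5

Let $Y_v$ denote the vertex set and spin of $C_v$. Suppose first that $\mathbb E_Uf=1$, and let $t_a=\nu(E_a)/\mathbb P_U(E_a)$. By (P2) we have $t_a\le1/\mathbb P_U(E_a)\le e^{O(|a|)}$. Since $t\log t-t+1\lesssim(\sqrt t-1)^2\log(e+t)$, Theorem 6 gives
$$\sum_{v\in U}\operatorname{Ent}_U\big(\mathbb E_U[f\mid Y_v]\big)=\sum_a|a|\,\mathbb P_U(E_a)(t_a\log t_a-t_a+1)\le C(\operatorname{Ent}_Uf+\mathcal J).\tag{3}$$
The two ends of (3) are homogeneous in $f$, so the normalization can be dropped.

Now sample $\xi\sim\mathbb P_V$ and give each vertex an independent exponential clock of rate one. When the clock of $v$ rings, reveal $Y_v$. Let $U_t$ be the set of vertices whose clusters are unrevealed at time $t$. By (P1), the configuration on $U_t$ has conditional law $\mathbb P_{U_t}$.

Let $\mathsf H(t)=\mathbb E\operatorname{Ent}_{U_t}f$, where the revealed spins are substituted into $f$. By the chain rule for entropy, $-\mathsf H'(t)$ is the expectation of the left side of (3) with $U=U_t$. Given $\xi$, the event $x\in U_t$ has probability $e^{-t|C_x|}$. Therefore
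$$-\mathsf H'(t)\le C\,\mathsf H(t)+C\sum_x\mathbb E\big[|C_x|e^{-t|C_x|}\operatorname{osc}_x^2\big].$$
Put $\mathcal D=\sum_x\mathbb E_\mu\operatorname{osc}_x^2$. Since $\int_0^\infty ke^{-tk}dt=1$, integration gives
$$\operatorname{Ent}_\mu f\le e^{CT}\big(\mathsf H(T)+C\mathcal D\big)\quad\text{for all }T>0.\tag{4}$$

To bound $\mathsf H(T)$ we use the shattering argument of [CLV]. On a connected set of $k$ vertices, comparison with the uniform measure gives $\operatorname{Ent}f\le C_0^k\sum_x\mathbb E\operatorname{osc}_x^2$. This inequality tensorizes over the components of $G[U_T]$.

The set $U_T$ is contained in the set of vertices whose clocks have not rung. The latter set is independent of $\xi$ and contains each vertex independently with probability $e^{-T}$. At most $(e\Delta)^k$ connected sets of size $k$ contain a given vertex, so
$$\mathsf H(T)\le\mathcal D\sum_{k\ge1}(C_0\,e\Delta\,e^{-T})^k\le\mathcal D$$
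for a large constant $T$.

Finally, changing the spins of a ball one at a time shows that $\mathcal D\lesssim\sum_x\mathbb E_\mu\operatorname{Var}_x\sqrt f$. The theorem follows from (4). ∎

### 3.2 Comparison of the three chains

*Proof of Theorem 1.* For the Glauber dynamics, $\operatorname{Var}_x\sqrt f\le\operatorname{Ent}_xf$. So Theorem 5 shows that each step contracts relative entropy by a factor $1-\Omega(1/n)$. The initial relative entropy is $O(n)$, and part 2 follows from Pinsker's inequality.

For the SW dynamics we give a short direct argument; a comparison of this type also appears in [BGPZ]. Let $g(\omega)$ be a density with respect to $\phi_V$, and let $f=\mathbb E[g\mid\sigma]$. Let $g_x$ be the conditional expectation of $g$ given $\sigma$ and the edges at $x$. Let $f^x(\sigma)$ be the value of $g_x$ when all these edges are closed.

Given $\sigma$, the edges at $x$ are all closed with probability at least $e^{-\beta\Delta}$. Moreover, $f^x$ does not depend on $\sigma_x$. Hence
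$$\mathbb E\operatorname{Var}_x\sqrt f\le\mathbb E\big(\sqrt f-\sqrt{f^x}\big)^2\le e^{\beta\Delta}\,\mathbb E\operatorname{Ent}(g_x\mid\sigma).$$
Given $\sigma$ the edges are independent, and each edge has two endpoints. Subadditivity of entropy therefore gives $\sum_x\operatorname{Ent}(g_x\mid\sigma)\le2\operatorname{Ent}(g\mid\sigma)$. By Theorem 5,
$$\operatorname{Ent}f\lesssim\mathbb E\operatorname{Ent}(g\mid\sigma)=\operatorname{Ent}g-\operatorname{Ent}f.\tag{5}$$
Thus the recoloring step contracts relative entropy by a constant factor, while the percolation step does not increase it. This gives the mixing bound in part 1, and linearizing gives the relaxation bound.

Inequality (5) also gives $\operatorname{Ent}g\lesssim\mathbb E\operatorname{Ent}(g\mid\sigma)$. The log-Sobolev inequality for independent Bernoulli variables and (P2) bound the right side by $O(1)\sum_e\mathbb E_\phi\operatorname{Var}_e\sqrt g$. Part 3 now follows in the same way as part 2. ∎

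## 4 Equilibrium estimates

### 4.1 Cluster sizes

The first lemma is a Menshikov-type sharpness argument. It uses an inequality of Hutchcroft [Hu, Proposition 3.1], which builds on [DRT]. For a monotonic measure $\phi$ on the edges of a graph, let $m_k=\max_u\phi[1-e^{-|C_u|/k}]$. Then
$$\sum_e\operatorname{Cov}\big(\mathbf 1\{|C_v|\ge k\},\omega_e\big)\ \ge\ \frac{1-e^{-1}-m_k}{2m_k}\,\phi(|C_v|\ge k).\tag{6}$$

**Lemma 7.** *There are constants $c_1,C_1>0$ such that $\mathbb E_Ue^{3c_1|C_v|}\le C_1$ for all $v\in U\subseteq V$.*

*Proof.* By (P2) we may take $U=V$. Write $m_k(b)$ and $\psi_k(b)=\max_v\phi(|C_v|\ge k)$ for these quantities at inverse temperature $b$. The $b$-derivative of $\phi(|C_v|\ge k)$ is at least the left side of (6). Hence, if $m_k(b)\le1/4$, then
$$\psi_k(b-s)\le e^{-s/(6m_k(b))}\quad\text{for }0<s<b.\tag{7}$$
Also, $m_{k'}\le k/k'+\psi_k$ for all $k,k'$.

Fix $b_0\in(\beta,\beta_u(\mathcal G))$ and a small constant $u_0>0$. By (P3), there is a constant $k_0$ with $m_{k_0}(b_0)\le u_0$. Define
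$$u_{i+1}=u_i^2,\qquad b_{i+1}=b_i-\sqrt{u_i},\qquad k_{i+1}=\lceil2k_i/u_i^2\rceil.$$
If $u_0$ is small enough, (7) and induction give $m_{k_i}(b_i)\le u_i$. Moreover, $k_{i+1}\le k_0u_i^{-5}$ and $\sum_i\sqrt{u_i}\le(b_0-\beta)/3$. So $m_k\lesssim k^{-1/5}$ at inverse temperature $b_0-(b_0-\beta)/3$.

Applying (7) with $s=(b_0-\beta)/3$ gives stretched exponential tails, and hence $m_k\lesssim1/k$. One more application gives exponential tails at $\beta$. ∎

The next lemma treats wired sets. Part (b) is the uniform integrability estimate mentioned in the introduction.

**Lemma 8.**

(a) *We have $\phi_U^A[\,|\mathcal C_A|\,]\lesssim|A|$. If $|A|\le m$, then $\phi_U^A\big[|\mathcal C_A|^2e^{c_1|\mathcal C_A|/m}\big]\lesssim m^2$.*

(b) *For every $\delta>0$ there is a constant $R$ such that, for all $X\subseteq V$,*
$$\sum_{x\in V}\min\big\{\theta(R),\ \phi_V^X(x\leftrightarrow X)\big\}\le\delta|X|.$$

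*Proof.* Reveal the clusters meeting $A$ one at a time. By (P1), (P2) and Lemma 7,
$$\phi_U^A[e^{3c_1|\mathcal C_A|}]\le(qC_1)^{|A|}.$$
Part (a) follows from Jensen's inequality.

For (b), let $T_j$ be the expected number of vertices of $\mathcal C_X$ at distance at least $j$ from $X$. For $j\ge1$, explore $\mathcal C_X$ using only edges that have an endpoint at distance less than $j$. Let $A_j$ be the set of vertices reached at distance exactly $j$.

Every vertex counted by $T_j$ is in $A_j$ or is joined to $A_j$ by unexplored edges, and these edges are dominated by $\phi_V^{A_j}$. By (a),
$$T_j\le C\,\mathbb E|A_j|\le C(T_j-T_{j+1}).$$
Hence $T_j\lesssim(1-1/C)^j|X|$. The sum in (b) is at most $\theta(R)\Delta^j|X|+T_j$. Choose $j$ first and then $R$. ∎

Given parameters $L$ and $\rho$, call a cluster *large* if it has at least $L$ vertices. Link two large clusters if they are within distance $\rho$, and call the resulting connected components *families*. Let $N(Y)$ be the total number of vertices in the families within distance $\rho$ of a set $Y\subseteq V$.

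**Lemma 9.** *For every $\rho$ and every $\varepsilon\in(0,c_1)$, if $L$ is large enough then $\mathbb E_Ue^{c_1N(Y)}\le e^{\varepsilon|Y|}$ for all $U$ and $Y$.*

*Proof.* Reveal, one at a time, the clusters of the vertices within distance $\rho$ of $Y$ or of a large cluster already found. Let $N_t$ be the number of vertices in the large clusters found in the first $t$ steps.

By (P1) and Lemma 7, $\exp(2c_1N_t-tC_1e^{-c_1L})$ is a supermartingale. The process stops after at most $\Delta^{\rho+1}(|Y|+N(Y))$ steps. It suffices to choose $L$ with $\Delta^{\rho+1}C_1e^{-c_1L}\le\varepsilon$. ∎

### 4.2 An entropy bound for local events

**Lemma 10.** *Let $O_i$ be events supported on sets $A_i\subseteq U$ with $|A_i|\le m$, and let $w_i>0$. Suppose that*
$$\sum_{i:\,y\in A_i}w_i\mathbf 1_{O_i}(\xi)\le\kappa\quad\text{for all }y\text{ and }\xi.$$
*Then $\sum_iw_iH(O_i)\lesssim\kappa\,m^2\operatorname{Ent}_Uf$ whenever $\mathbb E_Uf=1$.*

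*Proof.* We may assume $\kappa=1$. Let $|z_i|\le\lambda w_i$, where $\lambda=c/m^2$ for a small constant $c$. Write $p_i=\mathbb P_U(O_i)$. We claim that
$$\log\mathbb E_U\exp\Big(\sum_iz_i\mathbf 1_{O_i}\Big)\le\sum_ip_i\Big(z_i+\frac{z_i^2}{2\lambda w_i}\Big).\tag{8}$$
Assume this for now. Apply (2) with $z_i=\lambda w_i(\nu(O_i)-p_i)/(\nu(O_i)+p_i)$. This gives
$$\frac\lambda2\sum_iw_i\frac{(\nu(O_i)-p_i)^2}{\nu(O_i)+p_i}\le\operatorname{Ent}_Uf,$$
and the lemma follows.

To prove (8), enumerate $U$ as $v_1,v_2,\dots$. At step $t$ reveal the cluster of $v_t$, with its spin and edges, unless it is already revealed. Let $p_i(t)$ be the conditional probability of $O_i$ after step $t$. Let $D_i=|p_i(t)-p_i(t-1)|$, and let $k$ be the size of the cluster revealed at step $t$. Put $\Phi(k)=ke^{c_1k/m}$ and
$$\tau_i(v)=\phi_U^{A_i}\big[\Phi(|\mathcal C_{A_i}|)\mathbf 1\{v\in\mathcal C_{A_i}\}\big].$$
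By Lemma 8(a), $\sum_v\tau_i(v)\lesssim m^2$.

We apply Lemma 4 twice in the graph that is unrevealed before step $t$.

First, couple the laws with and without conditioning on the outcome of step $t$. Only events whose supports meet $\mathcal C$ can differ in the two configurations. So
$$\sum_iw_iD_i\le2\,\mathbb E|\mathcal C|\lesssim k.\tag{9}$$

Second, couple the laws with and without conditioning on $O_i$. The two clusters of $v_t$ coincide if $v_t\notin\mathcal C$, and otherwise both are contained in $\mathcal C$. Bayes' rule and (P2) then give
$$\mathbb E\big[\Phi(k)D_i\mid\text{first }t-1\text{ steps}\big]\le2\,p_i(t-1)\,\tau_i(v_t).\tag{10}$$

For a constant $C$ to be chosen, let
$$y_i(t)=z_i+\frac{Cz_i^2}{w_i}\sum_{t'>t}\tau_i(v_{t'}),\qquad M_t=\sum_iy_i(t)p_i(t).$$
If $c$ is small in terms of $C$, then $C\sum_v\tau_i(v)\le1/(2\lambda)$, so $|y_i(t)|\le2|z_i|$.

The variable $d=\sum_iy_i(t)(p_i(t)-p_i(t-1))$ has conditional mean zero. By (9) and the Cauchy-Schwarz inequality,
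$$|d|\le c_1k/m\qquad\text{and}\qquad d^2\lesssim k\sum_iD_iz_i^2/w_i.$$
Since $e^d\le1+d+d^2e^{|d|}$, inequality (10) shows that for a suitable $C$,
$$\log\mathbb E\big[e^d\mid\text{first }t-1\text{ steps}\big]\le C\sum_i\frac{z_i^2}{w_i}\,p_i(t-1)\,\tau_i(v_t)=d-(M_t-M_{t-1}).$$
So $e^{M_t}$ is a supermartingale. Its final value is $\exp(\sum_iz_i\mathbf 1_{O_i})$, and $M_0$ is at most the right side of (8). ∎

## 5 The cluster inequality: Proof of Theorem 6

Fix $U$ and $f$, and write $\mathbb P=\mathbb P_U$. We choose constants in the following order.

1. Let $\delta=10^{-5}$, and take $R$ from Lemma 8(b). In particular, $\theta(R)\le\delta$.
2. Let $\eta=\Delta^{-R-2}/4$ and $\varepsilon=c_1\eta/100$.
3. Choose $R_1>R+1$ so that $\varepsilon_1:=q^{\Delta^{R+2}}\Delta^{R+2}\,\theta(R_1-R)\le\delta\Delta^{-R-2}$.
4. Choose $\rho\ge2R_1+4$ so that $e^{\beta\Delta}\theta(\rho)\le\varepsilon$.
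5. Choose $L\ge\max\{\rho,1/\varepsilon\}$ so that Lemma 9 holds. The radius in Theorem 6 is $r=R+L$.
6. Let $K_0$ be a sufficiently large power of two.

We say that $a$ has *scale* $K$ if $K$ is a power of two and $K\le|a|<2K$.

A cluster $a$ is *crowded* if at least $\eta|a|$ vertices of $a^{+(2R+2)}\setminus a$ lie in large clusters. Split $E_a$ into the event $E_a^{\rm cr}$ that $a$ is crowded and the event $E_a^{\rm un}$ that it is not. Both events are supported on $a^{+(2R+L+2)}$. By (P1), Lemma 9 and Markov's inequality,
$$\mathbb P(E_a^{\rm cr})\le e^{-99\varepsilon|a|}\,\mathbb P(E_a).\tag{11}$$
Call $a$ *heavy* if $|a|\ge K_0$ and $\nu(E_a^{\rm cr})\ge e^{-10\varepsilon|a|}\mathbb P(E_a)$. The theorem follows from the next two lemmas.

**Lemma 11.** $\displaystyle\sum_{|a|\ge K_0}|a|^2H(E_a^{\rm un})\lesssim\operatorname{Ent}_Uf+\mathcal J$.

**Lemma 12.** $\displaystyle\sum_{a\text{ heavy}}|a|^2\nu(E_a^{\rm cr})\lesssim\operatorname{Ent}_Uf+\mathcal J$.

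*Proof of Theorem 6.* The terms with $|a|<K_0$ contribute $O(\operatorname{Ent}_Uf)$ by Lemma 10.

Let $|a|\ge K_0$, and write $u=\mathbb P(E_a^{\rm un})$. Then
$$\sqrt{H(E_a)}\le\sqrt{H(E_a^{\rm un})}+\Big|\sqrt{u+\nu(E_a^{\rm cr})}-\sqrt{u+\mathbb P(E_a^{\rm cr})}\Big|.$$
If $a$ is heavy, the square of the last term is at most $\nu(E_a^{\rm cr})$, by (11). Otherwise it is at most
$$\frac{(\nu(E_a^{\rm cr})-\mathbb P(E_a^{\rm cr}))^2}{\mathbb P(E_a)}\le4e^{-10\varepsilon|a|}H(E_a^{\rm cr}).$$
By Lemma 10, these last terms, weighted by $|a|^2$, contribute $O(K^4e^{-10\varepsilon K}\operatorname{Ent}_Uf)$ at scale $K$. This is summable over $K$. Lemmas 11 and 12 bound the remaining terms. ∎

### 5.1 Uncrowded clusters: Proof of Lemma 11

**Holes.** For $x\in U$, call $B_R(x)$ the *inner ball* and $B_{R+L}(x)$ the *outer ball*. Let $T_x$ be the set of vertices of $U$ joined to the complement of the outer ball by an open path avoiding the inner ball. Paths of length zero are allowed. The *pins* of $x$ are the vertices of $P_x=T_x\cap B_{R+1}(x)$. Every pin lies in a large cluster.

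Let $Q_x$ be the kernel that resamples $\xi$ from $\mathbb P$, conditionally on:

- the set $T_x$ and its spins;
- all edges that meet $T_x$ and avoid the inner ball.

This kernel is reversible, preserves $P_x$, changes only the outer ball, and depends only on $B_{R+L+1}(x)$. An open edge can leave $T_x$ only by going from a pin into the inner ball.

Let $\pi_x(\xi)=Q_x(\xi,\{x\leftrightarrow P_x\})$. By (P2) and (P3), $\pi_x\le\min\{\theta(R),\phi_V^X(x\leftrightarrow X)\}$ for every $X\supseteq P_x$. Lemma 8(b) gives
$$\sum_{x:\,P_x\subseteq X}\pi_x(\xi)\le\delta|X|\quad\text{for all }X\text{ and }\xi.\tag{12}$$

**The procedure.** Let $a$ have scale $K\ge K_0$. Put $j=\lfloor\sqrt K\rfloor$ and $M=4\Delta^{R+L+2}$. Sample $\xi^0\sim\mathbb P(\cdot\mid E_a^{\rm un})$. For $i=1,\dots,j$, choose $x_i$ uniformly among the vertices of $a$ that satisfy:

1. no other large cluster of $\xi^0$ is within distance $R+1$ of $x_i$;
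2. $x_i$ is at distance more than $2(R+L+1)$ from $x_1,\dots,x_{i-1}$;
3. after the outer balls of $x_1,\dots,x_{i-1}$ are removed, the open component of $x_i$ in $\xi^0$ has at least $K/(Mi)$ vertices.

Condition 1 excludes at most $|a|/4$ vertices, since $a$ is not crowded. Condition 2 excludes at most $K/4$, since $K_0$ is large. So does condition 3, since the removal leaves at most $i\Delta^{R+L+2}$ components. Thus each choice has probability at most $4/K$.

Obtain $\xi^i$ by applying $Q_{x_i}$ to $\xi^{i-1}$. By condition 2, these kernels commute and act independently.

Fix $K$, a configuration $\xi$ and a vertex $y$. Call $(x_1,\dots,x_i)$ *consistent* with $(\xi,y)$ if some run of the procedure at scale $K$ chooses these holes, has $\xi^i=\xi$, and has $y$ in $a$ but outside their outer balls.

**Claim 13.** *For $0\le i\le j$, the sum of $\prod_{l\le i}\pi_{x_l}(\xi)$ over all consistent tuples is at most $(e^8\delta K)^i$.*

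*Proof.* Let $i\ge1$ and $z=i/(\delta K)$. Give each $x$ an independent coin with success probability $z\pi_x(\xi)\le1/2$. Start with $S=C_y(\xi)$. While some untested $x$ has a pin in $S$, test its coin. If it succeeds, add to $S$ all clusters of $\xi$ that meet $P_x$.

Fix a consistent tuple and a run that produces it. Suppose that the coins of $x_1,\dots,x_i$ succeed when tested, and that all other tested coins fail. We make two observations.

First, every $x_l$ is tested. Follow an open path of $\xi^0$ from $y$ to $x_l$. Consider a maximal segment that avoids the inner balls and either starts at $y$ or joins two different inner balls. Such a segment lies in $T_{x_m}$ for every $m$, so it is still open in $\xi$, and its ends next to inner balls are pins. By induction along the path, each hole that the path visits is tested and has all its pins added to $S$.

Second, the tested vertices satisfy $\sum\pi_x\le4\delta K$. By condition 1, the pins of every $x_l$ belong to $a$. Hence $S\subseteq a\cup Z$, where $Z$ is the union of the outer balls. So every tested $x$ has $P_x\subseteq X$, where $X$ is the set of vertices of $(a\cup Z)^{+(2R+2)}$ that lie in large clusters of $\xi$. At distance more than $L$ from $Z$, a vertex lies in a large cluster of $\xi$ exactly when it does so in $\xi^0$. Therefore
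$$|X|\le|a|+\eta|a|+O(\sqrt K)\le4K,$$
and (12) applies.

It follows that the set of successes equals $\{x_1,\dots,x_i\}$ with probability at least $z^ie^{-8i}\prod_l\pi_{x_l}(\xi)$. These events are disjoint for different sets, and each set has at most $i^i$ orderings. The claim follows. ∎

**Completing the proof.** Let $c_a^i=\mathbb P(E_a^{\rm un})\,\mathbb Ef(\xi^i)$, so that $c_a^0=\nu(E_a^{\rm un})$. By the Cauchy-Schwarz inequality,
$$H(E_a^{\rm un})\le2\sum_{i=1}^j2^i\Big(\sqrt{c_a^i}-\sqrt{c_a^{i-1}}\Big)^2+2\Big(\sqrt{c_a^j}-\sqrt{\mathbb P(E_a^{\rm un})}\Big)^2.\tag{13}$$

By the triangle inequality in $L^2$, the $i$-th square in the sum is at most $\mathbb P(E_a^{\rm un})\,\mathbb E\operatorname{osc}^2_{x_i}(\xi^{i-1})$. In $\xi^0$, each $x_l$ is joined to its pins, and $a$ is determined as the cluster of any hole. We now reverse the first $i-1$ kernels and apply Claim 13 with $y=x$. Using $4e^8\delta\le1/8$ and condition 3, we get
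$$\sum_{a\text{ of scale }K}\mathbb P(E_a^{\rm un})\Pr\big[x_i=x,\ \xi^{i-1}=\xi\big]\le\mathbb P(\xi)\,\frac4K\,8^{1-i}\,\mathbf 1\{K\le Mi\,|C_x(\xi)|\}.$$
Multiply by $|a|^2\le4K^2$ and sum over powers of two $K$. The first term of (13) then contributes at most $O(M)\sum_ii\,4^{-i}\mathcal J\lesssim\mathcal J$.

For the last term of (13), define $h_a$ by
$$\mathbb P(E_a^{\rm un})\Pr[\xi^j=\xi]=\mathbb P(\xi)\,h_a(\xi).$$
By reversibility, $h_a(\xi)$ is obtained by summing, over tuples of holes, the expected probability that the procedure selects that tuple after the kernels are applied to $\xi$. So $h_a$ is supported on $A_a=a^{+(2R+L+2)}\cap U$. Write $h_a=\sum_Oh_a(O)\mathbf 1_O$, where $O$ ranges over the configurations on $A_a$. By the triangle inequality again,
$$\Big(\sqrt{c_a^j}-\sqrt{\mathbb P(E_a^{\rm un})}\Big)^2\le\sum_Oh_a(O)H(O).$$

If $y\in A_a$, then some vertex of $a$ outside the outer balls is within bounded distance of $y$. Applying Claim 13 to each possible such vertex gives
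$$\sum_{a\text{ of scale }K:\ y\in A_a}|a|^2h_a(\xi)\lesssim K^2\,8^{-j}.$$
Since $|A_a|\lesssim K$, Lemma 10 bounds the contribution of scale $K$ by $O(K^48^{-j}\operatorname{Ent}_Uf)$. This is summable over $K$. ∎

### 5.2 Crowded clusters: Proof of Lemma 12

Here the pins of neighboring clusters would spoil Claim 13. We therefore follow a single piece of the cluster and resample everything else near the hole.

**Rooted holes.** For $x,v\in U$ with $v\notin B_{R_1}(x)$, let $X$ be the set of vertices joined to $v$ by an open path avoiding $B_R(x)$. Let $P=X\cap B_{R+1}(x)$. Let $Q_{x,v}$ resample $\xi$ from $\mathbb P$, conditionally on:

- the set $X$, its spins, and all edges that meet $X$ and avoid $B_R(x)$;
- the configuration on $G[U\setminus B_{R_1}(x)]$.

This kernel is reversible. Call the edges that it resamples *free*. They are dominated by the random-cluster measure in which $P$ and the complement of $B_{R_1}(x)$ are wired together.

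Let $\mathcal A$ be the event that open free edges join $B_{R+1}(x)$ to the complement of $B_{R_1}(x)$. Removing the wiring at $P$ and using (P3) shows that $\mathcal A$ has probability at most $\varepsilon_1$ under the dominating measure.

If $x\leftrightarrow v$, then either $\mathcal A$ occurs or open free edges join $x$ to $P$. In the dominating measure, explore inward from the complement of $B_{R_1}(x)$. If $\mathcal A$ fails, what remains is wired only at $P$. Since $P\subseteq C_v(\xi)$, we get
$$Q_{x,v}(\xi,\{x\leftrightarrow v\})\le\varepsilon_1+\min\big\{\theta(R),\ \phi_V^{C_v(\xi)}(x\leftrightarrow C_v(\xi))\big\}.$$
The left side vanishes unless $x$ is within distance $R+1$ of $C_v(\xi)$. So Lemma 8(b) and the choice of $R_1$ give
$$\sum_xQ_{x,v}(\xi,\{x\leftrightarrow v\})\le2\delta\,|C_v(\xi)|.\tag{14}$$

Let $Q'_{x,v}\le2Q_{x,v}$ be the kernel $Q_{x,v}$ conditioned on the failure of $\mathcal A$. After it is applied, the cluster of $v$ is contained in $X\cup B_{R_1}(x)$.

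**The procedure.** Put $s=2R_1+L+4$ and $K_1=16\Delta^{s+1}$. We may assume $K_0>K_1$. We evolve a finite measure on pairs $(\xi,v)$. Initially it gives mass $\mathbb P(\xi)|C_v|$ to $(\xi,v)$ if $C_v$ is a heavy set $a$ and $\xi\in E_a^{\rm cr}$. The integral of $f$ against this measure is
$$\Sigma:=\sum_{a\text{ heavy}}|a|^2\nu(E_a^{\rm cr}).$$

At stage $i=0,1,\dots$, stop if $|C_v|\le K_12^i$. Otherwise choose a pair $(x,v')$ of vertices of $C_v$, uniformly among the pairs at distance more than $s$ from each other and from all earlier holes. There are at least $|C_v|^2/2$ such pairs. Apply $Q'_{x,v'}$, record $x$ as a hole, and make $v'$ the new root.

The root's cluster stays inside the union of $a$ and the balls of radius $R_1$ around the holes. So all holes and roots lie in $a$, and the procedure stops after at most $\lceil\log_2|a|\rceil$ holes.

We claim that the mass of $(\xi,v)$ at stage $i$ is at most
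$$(8\delta)^i\,\mathbb P(\xi)\,|C_v(\xi)|.\tag{15}$$
This holds for $i=0$. If it holds at stage $i$, then a cluster $C$ carries total mass at most $(8\delta)^i\mathbb P(\xi)|C|^2$, and each pair is chosen with probability at most $2/|C|^2$. By reversibility, the mass of $(\xi',v')$ at the next stage is at most
$$4(8\delta)^i\,\mathbb P(\xi')\sum_xQ_{x,v'}(\xi',\{x\leftrightarrow v'\}).$$
Now (14) completes the induction.

Each step satisfies $f(\xi)\le2f(\xi')+2\operatorname{osc}_x^2(\xi)$. We iterate this until the procedure stops. By (15), the oscillation terms at stage $i$ total at most $4(16\delta)^i\mathcal J$. A pair that stops at stage $i$ receives weight at most $K_1(32\delta)^i\mathbb P(\xi)$.

The final root lies in a large cluster, because it is at distance more than $s$ from every hole. Regard a family as a collection of vertex sets with their open edges. Let $\mathcal S$ be the set of families that occur as the family of the final root in some run, and write $|F|$ for the number of vertices in a family $F$. We have shown that
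$$\Sigma\le8\mathcal J+2K_1\sum_{F\in\mathcal S}|F|\;\nu(F\text{ is a family}).\tag{16}$$

Let $p(F)$ be the $\mathbb P$-probability that all clusters of $F$ are present. Two claims finish the proof.

**Claim 14.** $\displaystyle\varepsilon\sum_{F\in\mathcal S}|F|\,\nu(F\text{ is a family})\le\operatorname{Ent}_Uf+\sum_{F\in\mathcal S}e^{2\varepsilon|F|}p(F)$.

**Claim 15.** *We have $\sum_{F\in\mathcal S}e^{2\varepsilon|F|}p(F)\le\gamma\Sigma$, where $\gamma\to0$ as $K_0\to\infty$.*

Indeed, $K_1$ and $\varepsilon$ do not depend on $K_0$. So we may take $2K_1\gamma/\varepsilon\le1/2$, and (16) then yields Lemma 12. ∎

*Proof of Claim 14.* In a graph $G[W]$, the clusters of $F$ are present with probability $w(F)Z(W\setminus F)/Z(W)$, where $w(F)$ does not depend on $W$. Removing the vertices of $F$ one at a time writes the ratio as a product of $|F|$ factors. Each factor is $1/q$ times the probability that a vertex is isolated in the remaining graph.

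Each such probability is at least $e^{-\beta\Delta}$. Deleting vertices at distance more than $\rho$ amounts to conditioning on their edges being closed. By Lemma 4 and (P3), this changes the probability by at most $\theta(\rho)$, and hence by a factor of at most $e^\varepsilon$.

Distinct families are at distance more than $\rho$. By (P1), it follows that
$$\mathbb P(F_1,\dots,F_m\text{ are families})\le\prod_ie^{\varepsilon|F_i|}p(F_i)$$
for distinct $F_1,\dots,F_m$. Expanding the exponential as a product gives
$$\mathbb E\exp\Big(\varepsilon\sum_{F\in\mathcal S}|F|\mathbf 1\{F\text{ is a family}\}\Big)\le\prod_{F\in\mathcal S}\big(1+e^{2\varepsilon|F|}p(F)\big).$$
The claim follows from (2). ∎

*Proof of Claim 15.* For each $F\in\mathcal S$, fix a run that produces it. Group the families according to the initial set $a$ and the set of holes in this run. Consider one group. Let $Z$ be the union of the balls of radius $s$ around its holes, so that $|Z|\lesssim\log|a|$.

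We first show that each $F$ in the group contains $a\setminus Z$. The run changes the configuration only within distance $R_1+1$ of the holes. Take an initially open path from the final root to a vertex of $a\setminus Z$, and delete its parts inside these balls. The first and last segments, and every segment joining two different balls, remain open and lie in large clusters. Segment ends next to the same ball are within distance $2R_1+4\le\rho$. So these segments all belong to one family.

Consequently, $F$ also contains every vertex that is counted in the crowding of $a$ and is at distance more than $2R+L+2$ from $Z$. There are at least $\eta|a|/2$ such vertices when $K_0$ is large.

Now let $\omega$ be any edge configuration in which the clusters of some $F$ in the group are present. Define $\omega'$ by resetting every edge that meets $Z$: it is open exactly when both its endpoints are in $a$. All other edges that meet $a$ are determined by $F$, and they have the same state as at the start of the run. So the vertex set $a$ is a cluster of $\omega'$.

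Put $Y=a\cup Z^{+L}$, so that $|Y|\le2|a|$. Let $N=N(Y)$, computed for the restriction of $\omega'$ to $U\setminus a$. The crowding vertices found above still lie in large clusters, so $N\ge\eta|a|/2$.

Let $F^*$ be the family of $\omega$ that contains $a\setminus Z$. Each vertex of $F^*\setminus Y$ is linked to $Y$ by steps of length at most $\rho$ through vertices that lie in large clusters of $\omega'$. Hence $|F^*|\le|Y|+N$. Every family of the group that is present in $\omega$ is a subcollection of $F^*$. There are at most $2^{|F^*|/L}\le e^{\varepsilon|F^*|}$ such subcollections.

By (P2), the preimages of $\omega'$ have total probability at most $e^{O(|Z|)}\phi_U(\omega')$. Using (P1), Lemma 9 and $c_1\eta=100\varepsilon$, we conclude that the group contributes at most
$$e^{O(|Z|)}\,\mathbb P(E_a)\,e^{6\varepsilon|a|}\,\mathbb E_{U\setminus a}\big[e^{3\varepsilon N};\ N\ge\eta|a|/2\big]\le e^{O(|Z|)}\,\mathbb P(E_a)\,e^{-40\varepsilon|a|}.$$

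For each $a$ there are $e^{O(\log^2|a|)}$ groups. Since $a$ is heavy, $\mathbb P(E_a)e^{-10\varepsilon|a|}\le\nu(E_a^{\rm cr})$. The claim follows with $\gamma=\sup_{k\ge K_0}e^{O(\log^2k)-30\varepsilon k}$. ∎

## 6 Uniqueness thresholds: Proofs of Theorems 2 and 3

In each case it suffices to bound $\theta$. The resulting constants are uniform over each class of graphs, since Theorem 1 can be applied to the slowest graph of each size.

*Proof of Theorem 2.* For a subgraph $G$ of $\Gamma$, (P2) and (P3) show that the probability that $v$ reaches distance $k$ in $\Gamma$ is at most $\theta_\Gamma(k)$, provided the wired vertices are at least that far away. A path to $G$-distance $r>\Delta^{k+1}$ must leave the $\Gamma$-ball of radius $k$, but the wired sphere in $G$ may meet that ball. We therefore apply the proof of Theorem 1 with all balls and distances measured in $\Gamma$. That proof uses only the bound $|B_r(x)|\le\Delta^{r+1}$, the fact that edges join vertices at distance one, and (P3). All three hold, with $\Delta$ the degree of $\Gamma$ and $\theta=\theta_\Gamma$. For tori, balls of fixed radius coincide with those of $\mathbb Z^d$ when $n$ is large. This proves part 1.

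For part 2, with high probability every ball of radius $r_n$ in a random regular graph contains at most one cycle, for some $r_n\to\infty$. Let $\theta_{\mathbb T}$ refer to the $\Delta$-regular tree, and let $2r\le r_n$.

If $B_r(v)$ is a tree, then $v$ is joined to $S_{2r}(v)$ with probability at most $\theta_{\mathbb T}(r)$. Otherwise delete an edge $e$ of the cycle. This changes the law of the other edges by a factor of at most $q$. If $v$ is joined to $S_{2r}(v)$, then $v$ or an endpoint of $e$ is joined to it without using $e$. Hence $\theta_G(2r)\le3q\,\theta_{\mathbb T}(r)$, which tends to zero for $\beta<\beta_u(q,\Delta)$. ∎

For Theorem 3, we compare the set of vertices with spin 1 to an Ising model in a field. This is the rank-two approximation studied in [BBC]. Put
$$d=\Delta-1,\quad B=e^\beta,\quad B'=\frac{B+q-2}{q-1},\quad J=\tfrac14\log(BB'),\quad h=\tfrac12\log(q-1)-\tfrac\Delta4\log\frac B{B'}.$$

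**Lemma 16.** *Suppose that $\beta<\beta_u(q,\Delta)$ and $h>0$. There is $r_0$ such that, on every graph of maximum degree at most $\Delta$, for all $v$ and $r$ and all $W\subseteq B_{r-r_0-1}(v)$,*
$$\mu\big(\sigma\equiv1\text{ on }W\mid\sigma\equiv1\text{ on }S_r(v)\big)\le e^{-2h|W|}.$$

*Proof.* We work in $B_r(v)$. Let $S$ be the set of vertices with spin 1, let $T$ be its complement, and let $e(\cdot)$ count induced edges. The weight of $S$ is $B^{e(S)}$ times the $(q-1)$-state Potts partition function of $T$.

Adding an edge multiplies that partition function by at least $B'$. So its ratio to $(q-1)^{|T|}B'^{\,e(T)}$ is increasing in $T$. By the FKG inequality, it suffices to prove the bound for the weights $B^{e(S)}(q-1)^{|T|}B'^{\,e(T)}$. With spin $+$ on $T$ and $-$ on $S$, these define an Ising model with coupling $J$, all fields at least $h$, and boundary condition $-$ on $S_r(v)$.

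Let $\Psi(t)=\operatorname{artanh}(\tanh J\tanh t)$. Suppose that $t=h+d\Psi(t)$ for some $t\le0$, and define $x>0$ by $x^d=(q-1)e^{-2t}\sqrt{B'/B}$. Then $x>1$ because $h>0$, and the equation becomes
$$(B-1)(x^d-x)=(x-1)(x^d+q-1).$$
This contradicts (1). So the sequence defined by $a_0=-\infty$ and $a_{k+1}=h+d\Psi(\min\{a_k,0\})$ is nondecreasing and satisfies $a_{r_0}\ge0$ for some $r_0$.

Consider two copies of the Ising model with the same boundary condition, in which some further vertices are pinned to opposite values in the two copies. Let $t(x)$ and $\bar t(x)$ be half the log-odds of spin $+$ at an unpinned vertex $x$ in the two copies, and set $A(x)=(t(x)+\bar t(x))/2$.

Weitz's recursion [W] expresses $t(x)$ as the field at $x$ plus $\sum_i\Psi(t_i(u_i))$, where the $u_i$ are the neighbors of $x$. To compute $t_i$, the vertex $x$ is split into one copy per edge, the $i$-th copy is deleted, the earlier copies are pinned to $+$, and the later ones to $-$. For $\bar t$ we use the reverse order of the neighbors. The two $i$-th systems then again have opposite pinnings.

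An oppositely pinned neighbor contributes zero to $A(x)$, and a boundary neighbor contributes $\Psi(-\infty)$. The function $\Psi$ is odd and increasing, and $\Psi'(t)$ decreases in $|t|$. As in [BKMP, MS], this implies
$$\tfrac12\big(\Psi(t)+\Psi(\bar t)\big)\ge\Psi\big(\min\{\tfrac12(t+\bar t),0\}\big).$$
By induction, $A(x)\ge a_k$ whenever $x$ has degree at most $d$ and is at distance at least $k$ from the boundary. One more step shows that $A(x)\ge h$ for every unpinned $x\in W$.

Finally, change the spins of $W$ from all $-$ to all $+$ one at a time, once in some order and once in the reverse order. Each vertex sees opposite pinnings in the two passes. Averaging the two telescoping sums gives
$$\log\frac{\Pr[W\equiv+]}{\Pr[W\equiv-]}\ge2h|W|,$$
which proves the lemma. ∎

*Proof of Theorem 3.* Take $x=(10q)^{1/d}$ in (1). For $q\ge15$ this gives $B\le1+1.2(x-1)\le x^{1.2}$. Since $\Delta/(2d)\le3/4$, we get
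$$e^{-2h}\le\frac{(10q)^{0.9}}{q-1}\qquad\text{and}\qquad dp\le d\beta\le1.2\log(10q).$$
So there is an absolute constant $q_0$ such that $h>0$ and $dp\,e^{-2h}<1$ for all $q\ge q_0$ and $\Delta\ge3$.

Pin $S_r(v)$ to spin 1 in the Edwards-Sokal measure. If $v$ is joined to $S_r(v)$, then there is an open self-avoiding path from $v$ with $\ell=r-r_0-1$ edges, all of whose vertices have spin 1. By Lemma 16 and a union bound,
$$\theta(r)\le\Delta\,(dp\,e^{-2h})^\ell.$$
This tends to zero uniformly in the graph, and Theorem 1 applies. ∎

## References

- [BBC] F. Bencs, M. Borbényi, P. Csikvári. Random cluster model on regular graphs. *Comm. Math. Phys.*, 2023.
- [BCCPSV] A. Blanca, P. Caputo, Z. Chen, D. Parisi, D. Štefankovič, E. Vigoda. On mixing of Markov chains: coupling, spectral independence, and entropy factorization. *Electron. J. Probab.*, 2022.
- [BCPSV] A. Blanca, P. Caputo, D. Parisi, A. Sinclair, E. Vigoda. Entropy decay in the Swendsen-Wang dynamics on $\mathbb Z^d$. *STOC*, 2021.
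- [BCSV] A. Blanca, Z. Chen, D. Štefankovič, E. Vigoda. The Swendsen-Wang dynamics on trees. arXiv:2007.08068.
- [BG] A. Blanca, R. Gheissari. Random-cluster dynamics on random regular graphs in tree uniqueness. *Comm. Math. Phys.*, 2021.
- [BGP] M. Bordewich, C. Greenhill, V. Patel. Mixing of the Glauber dynamics for the ferromagnetic Potts model. *Random Structures Algorithms*, 2016.
- [BGPZ] A. Blanca, R. Gheissari, H. Park, X. Zhang. Rapid mixing of Potts Glauber dynamics throughout uniqueness. arXiv:2610.42059.
- [BKMP] N. Berger, C. Kenyon, E. Mossel, Y. Peres. Glauber dynamics on trees and hyperbolic graphs. *Probab. Theory Related Fields*, 2005.
- [CE] Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. *FOCS*, 2022.
- [CGGRSV] A. Coja-Oghlan, A. Galanis, L. A. Goldberg, J. B. Ravelomanana, D. Štefankovič, E. Vigoda. Metastability of the Potts ferromagnet on random regular graphs. *Comm. Math. Phys.*, 2023.
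- [CLV] Z. Chen, K. Liu, E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. *STOC*, 2021.
- [DRT] H. Duminil-Copin, A. Raoufi, V. Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. *Ann. of Math.*, 2019.
- [G] G. Grimmett. *The Random-Cluster Model*. Springer, 2006.
- [Hä] O. Häggström. The random-cluster model on a homogeneous tree. *Probab. Theory Related Fields*, 1996.
- [HSi] T. Hayes, A. Sinclair. A general lower bound for mixing of single-site dynamics on graphs. *Ann. Appl. Probab.*, 2007.
- [HSp] M. Harel, Y. Spinka. Finitary codings for the random-cluster model and other infinite-range monotone models. *Electron. J. Probab.*, 2022.
- [Hu] T. Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. *Probab. Math. Phys.*, 2020.
- [MO] F. Martinelli, E. Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region, II. *Comm. Math. Phys.*, 1994.
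- [MS] E. Mossel, A. Sly. Exact thresholds for Ising-Gibbs samplers on general graphs. *Ann. Probab.*, 2013.
- [W] D. Weitz. Counting independent sets up to the tree threshold. *STOC*, 2006.
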